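\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Gsc}{G^{\mathrm{sc}}}
\newcommand{\fSt}{f_{\mathrm{St}}}
\newcommand{\pair}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title[Non-ordinary points]{Non-ordinary points of wildly ramified local systems}
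\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a curve over a finite field and an integer $n$, we show that one finite
set contains the non-ordinary points of all generically ordinary local systems
of rank $n$, however wild their ramification. On the multiplicative group this
set is empty, and every local system with a single Jordan block at the origin is
ordinary everywhere. We prove the last two statements for automorphic forms on
any split almost simple group.
\end{abstract}

\subjclass[2020]{11F70, 14F20, 14G17}
\keywords{Newton polygons, local systems, wild ramification, Hecke operators modulo $p$}

\maketitle

\section{Introduction}

The Newton polygon of a local system on a curve over a finite field is constant
outside a finite set of points, and little is known about the position of this
set. For the Legendre family it consists of the supersingular parameters. For
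Kloosterman sums it is empty. In both examples the generic slopes are
consecutive integers. Following \cite{xz}, we call a local system of rank $n$
\emph{ordinary} at a point when its slopes there have the form
$c,c+1,\dots,c+n-1$. By a theorem of V.~Lafforgue \cite{vl}, no irreducible
local system has a lower polygon with the same endpoints. We consider three
questions.
\begin{itemize}
\item Fix the curve and the rank, but not the ramification. Do the non-ordinary
points of all generically ordinary local systems lie in one finite set?
\item Is a local system on $\Gm$ with a single Jordan block at $0$ ordinary
everywhere, whatever its ramification at $\infty$?
\item Does the same hold for a cusp form on a split group over $\F_q(t)$ which
is unramified on $\Gm$ and Steinberg at $0$?
\end{itemize}
We show that the answer is yes in each case (Theorems \ref{uniform},
\ref{galois} and \ref{auto} respectively), with no condition on the
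characteristic.

\medskip

Here is what was known. Drinfeld and Kedlaya \cite{dk} show that each single
local system has finitely many exceptional points. If the Swan conductors are
bounded, there are only finitely many irreducible local systems of given rank up
to twist \cite{har,ll}, so the first question is about unbounded wild
ramification. The second has a positive answer for Kloosterman sheaves, by Dwork
\cite{dw} and Sperber \cite{sp}; see \cite{qx} for hypergeometric sheaves. Xu
and Zhu \cite[Theorem 1.2.4, Remark 1.2.5]{xz} raised the third question for the
eigenforms of Heinloth, Ng\^o and Yun \cite{hny}, and answered it for the
classical groups and $G_2$. These results concern rigid objects with small
ramification, and their proofs rest on explicit exponential sums or differential
equations. We do not know a printed source for the questions in the generality
above. On the automorphic side the closest result is Hattori's theorem
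\cite{hat} that Hecke operators act trivially on $U_t$-ordinary Drinfeld cusp
forms of level $\Gamma_1(t^r)$. It is a precursor, for $\GL_2$, of Proposition
\ref{modp} below.

\medskip

The uniformity has concrete consequences. For a given curve, one finite set
contains the non-ordinary fibres of all generically ordinary abelian schemes
with real multiplication, in all dimensions. For a given
$\mathfrak n\in\F_q[t]$, the Drinfeld modular Jacobians $J_0(\mathfrak n^r)$,
$r\geq1$, are simultaneously ordinary at all but finitely many primes. When
$\mathfrak n=t$ they are ordinary at every prime other than $t$. The size of the
gaps between the slopes matters: with smaller gaps, the polygon of a rank two
local system on the affine line can jump at any prescribed point.

\medskip

The method is to read each vertex of the Newton polygon from a congruence. A
suitably normalized Hecke eigenvalue is integral, as in \cite{vl}, and its
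residue plays the role of a Hasse invariant. Since a $p$-group acting in
characteristic $p$ has fixed vectors, these residues already occur at tame
level. This device is familiar for modular forms, see \cite{as}. At tame level we
use the unipotent automorphisms of unstable bundles, which cancel all terms of a
Hecke operator but one. On $\Gm$ we also use the description of automorphic
functions by an affine Hecke algebra, which goes back at Iwahori level at least
to \cite{pr}. The vanishing in Lemma \ref{lines} is a global form of the
supersingularity of characters studied by Vign\'eras \cite{vi} and Ollivier
\cite{ol}; we prove it directly.

\medskip

Section 2 fixes the notation and states the results that we quote, and Section 3
contains three general lemmas. We treat an arbitrary curve in Section 4 and the
multiplicative group in Section 5. The applications are in Section 6.

\section{Slopes and Hecke eigenvalues}

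Let $k=\F_q$ have characteristic $p$. Let $v$ be the valuation of
$\overline\Q_p$, with ring $\overline\Z_p$, maximal ideal $\mathfrak m$ and
residue field $\overline\F_p$. We fix a square root of $q$, a prime $\ell\neq p$
and an isomorphism $\overline\Q_\ell\simeq\overline\Q_p$.

Let $X$ be a smooth projective geometrically connected curve of genus $\gamma$
over $k$, with function field $F$ and ad\`ele ring $\A$. Let $S$ be a finite set
of closed points, also viewed as a reduced divisor, and $U=X\setminus S$. For a
closed point $a$ we write $F_a$, $\cO_a$, $k_a$ for the completion, its ring of
integers and its residue field. We set $q_a=\#k_a$ and denote a uniformizer by
$\varpi_a$.

\subsection{Eigenforms}

Let $G$ be a split reductive group over $k$, with centre $Z$, split maximal
torus $T$ and Borel subgroup $B=TN$. Let $\rho$ be half the sum of the positive
roots and $w_0$ the longest element of the Weyl group. A dominant cocharacter
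$\lambda$ of $T$ is the highest weight of an irreducible representation
$V_\lambda$ of the dual group. We denote its weight multiplicities by
$m_\lambda(\mu)$ and put $\lambda^*=-w_0\lambda$.

Set $K_a=G(\cO_a)$ and $K^S=\prod_{a\in U}K_a$. By the Satake isomorphism there
is a unique compactly supported bi-$K_a$-invariant function $\sigma_{\lambda,a}$
on $G(F_a)$ such that
\begin{equation}\label{satake}
\sum_{x\in N(F_a)\varpi_a^\mu K_a/K_a}\sigma_{\lambda,a}(x)
=q_a^{\pair{\lambda+\mu,\rho}}m_\lambda(\mu)
\end{equation}
for every cocharacter $\mu$. It has \emph{integer} values, and is supported on
the double cosets $K_a\varpi_a^\mu K_a$ with $\mu\leq\lambda$ dominant
\cite[\S\S3--4]{gr}. Hence the operator
$$\Theta_{\lambda,a}f(g)=\sum_{x\in G(F_a)/K_a}\sigma_{\lambda,a}(x)f(gx)$$
acts on right $K_a$-invariant functions with values in any ring.

\begin{definition}
An \emph{eigenform} is a nonzero function
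$f:G(F)\backslash G(\A)/K^S\to\overline\Q_p$ which is fixed by an open subgroup
of $\prod_{x\in S}G(F_x)$, has compact support modulo $G(F)Z(\A)$, and is an
eigenvector of all the $\Theta_{\lambda,a}$, $a\in U$.
\end{definition}

The eigenvalues have the form
$$c_{\lambda,a}=q_a^{\pair{\lambda,\rho}}\Tr(s_a\mid V_\lambda),$$
where the \emph{Satake parameter} $s_a$ lies in the dual torus and is unique up
to the Weyl group. The \emph{Newton point} $\nu_a$ is defined by
$v(\mu(s_a))=\pair{\mu,\nu_a}v(q_a)$ for all $\mu$, with $s_a$ chosen so that
$\nu_a$ is dominant. Some conventions replace $s_a$ by $s_a^{-1}$; this affects
none of our statements.

\subsection{Local systems}

A \emph{local system} on $U$ is a lisse $\overline\Q_\ell$-sheaf $\cL$. Its
\emph{slopes} at a closed point $a$ are the numbers $v(\alpha)/v(q_a)$, where
$\alpha$ runs through the eigenvalues of Frobenius at $a$. We use the following
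results.

\begin{itemize}
\item[(A)] After a twist by a character of $\mathrm{Gal}(\overline k/k)$, the
determinant of $\cL$ has finite order \cite[1.3.4]{de}. Such a twist adds the
same constant to all slopes. In particular the mean of the slopes at $a$ does
not depend on $a$.

\item[(B)] Let $\cL$ be irreducible of rank $n$, with determinant of finite
order. There is a cuspidal representation $\Pi$ of $\GL_n(\A)$, with central
character of finite order and unramified on $U$, whose Satake parameters are
given by the Frobenius eigenvalues of $\cL$. It matches $\cL$ at every place
under the local Langlands correspondence \cite[VI.9, VII.5]{ll}. In particular,
if the nilpotent monodromy operator at $x\in S$ has a single Jordan block, then
$\Pi_x$ is a twist of the Steinberg representation. Cusp forms have compact
support modulo the centre \cite{har}, so the nonzero $K^S$-fixed vectors of
$\Pi$ are eigenforms.

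\item[(C)] For $\cL$ as in (B), the sum of the $i$ largest slopes at any point
is at most $i(n-i)/2$ \cite[Corollaire 2.2]{vl}. For each $i$, this sum takes
its maximal value at all but finitely many points \cite[Theorem 1.3.3]{dk}.
Hence if $\cL$ is ordinary at one point, it is ordinary at all but finitely
many.
\end{itemize}

\section{Three general lemmas}

\subsection{Passing to constituents}

\begin{lemma}\label{constituents}
Suppose that $\cL$ is ordinary at $a$. Then so are its irreducible constituents.
If these are also ordinary at $b$, then $\cL$ is ordinary at $b$.
\end{lemma}

\begin{proof}
The slopes at $a$ of a constituent of rank $m$ differ pairwise by at least $1$.
So the largest exceeds their mean by at least $(m-1)/2$, with equality only if
the constituent is ordinary at $a$. Equality holds by (A) and (C). If the
constituent is also ordinary at $b$, its slopes at $a$ and $b$ coincide, since
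they have the same mean. This gives the second assertion.
\end{proof}

\subsection{A congruence for the first slope}

\begin{lemma}\label{vertex}
Suppose that $c_{\lambda,a}\in\overline\Z_p$ for every dominant $\lambda$. Then
$\pair{\lambda^*,\nu_a}\leq\pair{\lambda^*,\rho}$, and equality holds if and
only if $c_{\lambda,a}$ is a unit.
\end{lemma}

\begin{proof}
Let $M$ be the endomorphism $q_a^{\pair{\lambda,\rho}}s_a$ of $V_\lambda$. The
least valuation of its eigenvalues is $\pair{\lambda^*,\rho-\nu_a}v(q_a)$.

Let $j\geq2$. Since $m_\lambda(\lambda)=1$, the representation
$\bigwedge^jV_\lambda$ is a sum of representations $V_\mu$ with $\mu<j\lambda$.
So the trace of $\bigwedge^jM$ is a sum of terms
$q_a^{\pair{j\lambda-\mu,\rho}}c_{\mu,a}$ with positive exponent. Thus
$\det(1-zM)$ has integral coefficients and
$$\det(1-zM)\equiv1-c_{\lambda,a}z\mod\mathfrak m.$$
All eigenvalues of $M$ are therefore integral, and one of them is a unit exactly
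when $c_{\lambda,a}$ is.
\end{proof}

\subsection{Removing the wild level}

\begin{lemma}\label{reduce}
Let $f$ be an eigenform taking finitely many values, and let $J$ be a pro-$p$
subgroup of $\prod_{x\in S}G(F_x)$. Then the $c_{\lambda,a}$ are integral, and
there is a nonzero $J$-invariant function $\bar f$ with values in
$\overline\F_p$ such that
$$\Theta_{\lambda,a}\bar f=(c_{\lambda,a}\bmod\mathfrak m)\,\bar f
\quad\text{for all }\lambda,a.$$
We can take for $\bar f$ a finite linear combination of right $J$-translates of
the reduction of a scalar multiple of $f$.
\end{lemma}

\begin{proof}
Scale $f$ so that its values are integral and one of them is a unit. Evaluating
$\Theta_{\lambda,a}f=c_{\lambda,a}f$ at a point where $f$ is a unit shows that
$c_{\lambda,a}$ is integral. The $J$-translates of $f\bmod\mathfrak m$ span a
nonzero finite dimensional space on which $J$ acts through a finite $p$-group.
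This space has a nonzero fixed vector. Its elements have the stated eigenvalues,
because $J$ commutes with the $\Theta_{\lambda,a}$.
\end{proof}

\section{The non-ordinary points on an arbitrary curve}

In this section $G=\GL_n$ and $J=\prod_{x\in S}(1+\varpi_xM_n(\cO_x))$. The set
$G(F)\backslash G(\A)/JK^S$ classifies vector bundles $E$ of rank $n$ on $X$
with a trivialization over $S$. We write $\mu_{\max}(E)$ and $\mu_{\min}(E)$ for
the extreme Harder--Narasimhan slopes, and $E|_a$ for the fibre at $a$.

For $a\in U$ and a $k_a$-subspace $L\subset E|_a$, let $E_L\subset E$ be the
sheaf of sections whose value at $a$ lies in $L$. It inherits the trivialization
over $S$. For $1\leq i\leq n-1$ the operator
$$\Theta_{i,a}f(E)=\sum_{\dim L=i}f(E_L)$$
is $\Theta_{\lambda,a}$ for a minuscule $\lambda$. Its eigenvalue $c_{i,a}$ is
$q_a^{i(n-i)/2}$ times the elementary symmetric function of degree $n-i$ in the
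entries of $s_a$. The points $(j,-j(n-j)/2)$, $0\leq j\leq n$, are the vertices
of the polygon with slopes $-\frac{n-1}2,\dots,\frac{n-1}2$. So for $\cL$ as in
(B) we have
\begin{equation}\label{criterion}
\cL\text{ is ordinary at }a\iff c_{1,a},\dots,c_{n-1,a}\text{ are units}.
\end{equation}

The bound in the next lemma does not depend on the point $a$.

\begin{lemma}\label{support}
Let $\bar f$ be an $\overline\F_p$-valued function on
$G(F)\backslash G(\A)/JK^S$ such that $\mu_{\max}-\mu_{\min}$ is bounded on its
support. Suppose that for some $a\in U$ we have
$\Theta_{i,a}\bar f=c_i\bar f$ with $c_i\neq0$, for $1\leq i\leq n-1$. If
$\bar f(E)\neq0$, then consecutive Harder--Narasimhan slopes of $E$ differ by at
most $2\gamma-1+\deg S$.
\end{lemma}

\begin{proof}
Let $E_1\subset E$ be a subbundle of rank $i$, $0<i<n$, whose quotient $Q$
satisfies
\begin{equation}\label{gap}
\mu_{\min}(E_1)-\mu_{\max}(Q)>2\gamma-1+\deg S.
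\end{equation}
We have to show that $\bar f(E)=0$. Put $V=Q^\vee\otimes E_1(-S)$. For a
geometric point $x$, the space $H^1(V(-x))$ is dual to
$\Hom(E_1(-S-x),Q\otimes\Omega^1_X)$, which vanishes by (\ref{gap}). Thus $V$ is
generated by its global sections.

The finite $p$-group $H^0(X,V)$ acts on $E$ by the automorphisms $1+\varphi$,
and these respect the trivialization over $S$. It permutes the subspaces
$L\subset E|_a$ of dimension $i$, and $\bar f(E_L)$ is constant on each orbit.
As we are in characteristic $p$, only the fixed subspaces contribute to
$\Theta_{i,a}\bar f(E)$.

A fixed $L$ is stable under every $\varphi|_a$, hence under the $k_a$-span of
these maps, which is $\Hom(Q|_a,E_1|_a)$. So $L$ either is contained in
$E_1|_a$ or contains it. By dimension $L=E_1|_a$. Writing $E'$ for the
corresponding bundle $E_L$, we get
$$c_i\bar f(E)=\bar f(E').$$

Now $E_1$ is a subbundle of $E'$ with quotient $Q(-a)$, so (\ref{gap}) holds for
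$E'$ too. After $m$ steps we obtain $c_i^m\bar f(E)=\bar f(E^{(m)})$, where
$E^{(m)}$ is an extension of $Q(-ma)$ by $E_1$. The difference
$\mu_{\max}(E^{(m)})-\mu_{\min}(E^{(m)})$ tends to infinity, so the right hand
side vanishes for large $m$.
\end{proof}

We can now answer the first question.

\begin{theorem}\label{uniform}
For every $U$ and $n$ there is a finite set $\Sigma(U,n)$ of closed points of
$U$ with the following property. If a local system of rank at most $n$ on $U$ is
ordinary at one closed point, then it is ordinary at every closed point outside
$\Sigma(U,n)$.
\end{theorem}

\begin{proof}
By Lemma \ref{constituents} it is enough to treat irreducible local systems of a
given rank $n\geq2$. Fix a closed point $b\in U$. Let $\mathcal B$ be the set of
bundles of rank $n$, trivialized over $S$, which satisfy the conclusion of Lemma
\ref{support}, taken modulo $E\mapsto E(b)$. Each class has a representative of
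degree between $0$ and $n\deg b$, and $\mu_{\max}$ is bounded on these
representatives. Since $k$ is finite, $\mathcal B$ is finite.

Let $\cL$ be irreducible of rank $n$ and ordinary at some point. After a twist
as in (A), we may assume that $\det\cL$ has finite order and that the central
character of $\Pi$ is trivial on $\varpi_b$. An eigenform in $\Pi$ then takes
finitely many values, and Lemma \ref{reduce} gives a function $\bar f$ of level
$J$. It is invariant under $E\mapsto E(b)$, and its support is compact modulo the
centre. By (\ref{criterion}) it satisfies the hypotheses of Lemma \ref{support},
so it is supported on $\mathcal B$.

Eigenvectors with distinct systems of eigenvalues are linearly independent.
Hence, as $\cL$ varies, at most $\#\mathcal B$ systems
$(c_{i,a}\bmod\mathfrak m)_{i,a}$ occur. By (\ref{criterion}) this system
determines the set of non-ordinary points of $\cL$, and that set is finite by
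(C). We take the union of these finitely many finite sets.
\end{proof}

\section{The multiplicative group}

Now $F=k(t)$ and $S=\{0,\infty\}$. Up to Proposition \ref{modp} we assume that
$G$ is almost simple and simply connected. Our aim is to find all the systems of
eigenvalues modulo $p$.

Let $I_0$ and $J_0$ be the preimages of $B(k)$ and $N(k)$ in $G(\cO_0)$. Let
$J_\infty$ be the preimage in $G(\cO_\infty)$ of the opposite unipotent group.
The groups $J_0$ and $J_\infty$ are pro-$p$. Put
$J_-=G(k[t,t^{-1}])\cap J_\infty$, and let $\cW$ be the group of
$k[t,t^{-1}]$-points of the normalizer of $T$. By uniformization and the
Birkhoff decomposition (see \cite[\S1.4]{hny}), we have bijections
$$\cW\ \simeq\ J_-\backslash G(F_0)/J_0\ \simeq\
G(F)\backslash G(\A)/J_0J_\infty K^S,$$
where $n\in\cW$ is placed at $0$. (Distinct elements of a coset $nT(k)$ remain
distinct, because $I_0\cap n^{-1}J_-n$ is a finite $p$-group.) We view functions
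of level $J_0J_\infty$ as functions on $\cW$.

The quotient $\cW/T(k)$ is the affine Weyl group. Let $\Delta$ be its set of
simple reflections and $l$ its length function, which we pull back to $\cW$. An
affine root $(\beta,m)$ has root group $N_\beta(kt^m)$. This group lies in $J_0$
if the affine root is positive, and in $J_-$ if it is negative. For
$s\in\Delta$, the simple affine root $\alpha_s=(\beta_s,m_s)$ gives a
homomorphism $\SL_2(k)\to G(k[t,t^{-1}])$. We denote the images of
$$\begin{pmatrix}1&c\\0&1\end{pmatrix},\quad
\begin{pmatrix}1&0\\c&1\end{pmatrix},\quad
\begin{pmatrix}c&0\\0&c^{-1}\end{pmatrix},\quad
\begin{pmatrix}0&1\\-1&0\end{pmatrix}$$
by $u_s(c)$, $u_s^-(c)$, $h_s(c)$ and $n_s$. We call $s$ an \emph{ascent} of $n$
if $l(nn_s)>l(n)$, that is, if $n\alpha_s$ is positive. Every $n$ has an ascent,
since the affine Weyl group is infinite. All the $s$ are ascents only when
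$l(n)=0$.

On $J_0$-invariant functions we have the Hecke operators at the place $0$
$$T_sf(g)=\sum_{c\in k}f(gu_s(c)n_s),\qquad T_\tau f(g)=f(g\tau)
\qquad(s\in\Delta,\ \tau\in T(k)).$$
On functions on $\cW$ they are given by integer matrices with finitely many
nonzero entries in each row. Let $\cH$ be the ring generated by these matrices.

\begin{lemma}\label{Ts}
For a function $f$ on $\cW$ we have
$$T_sf(n)=\begin{cases}
f(nn_s)+\sum_{c\in k^\times}f(nh_s(c))&\text{if $s$ is an ascent of $n$},\\
qf(nn_s)&\text{otherwise}.\end{cases}$$
\end{lemma}

\begin{proof}
If $s$ is not an ascent, then $nu_s(c)n^{-1}\in J_-$, and all $q$ terms equal
$f(nn_s)$. If it is an ascent, then $nu_s^-(c)n^{-1}\in J_-$. For $c\neq0$ we
then use the identity $u_s(c)n_s=u_s^-(c^{-1})h_s(-c)u_s(-c^{-1})$.
\end{proof}

\begin{lemma}\label{inH}
As an operator on functions on $\cW$, each $\Theta_{\lambda,a}$ belongs to $\cH$.
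\end{lemma}

\begin{proof}
Put $R_s=T_s-\sum_{c\neq0}T_{h_s(c)}$, so that $R_sf(n)=f(nn_s)$ when $s$ is an
ascent of $n$. Write $n=n_{s_1}\cdots n_{s_r}\tau$ with $r=l(n)$. The element
$A_n=R_{s_1}\cdots R_{s_r}T_\tau$ of $\cH$ satisfies $(A_nf)(1)=f(n)$ for all
$f$. Exchanging the roles of $0$ and $\infty$, we find in the same way a Hecke
operator $A'_n$ at the place $\infty$ with $(A'_nf)(1)=f(n)$ for all $f$.

Let $\Theta=\Theta_{\lambda,a}$. We can write $(\Theta f)(1)=\sum b_nf(n)$, a
finite sum with integers $b_n$ independent of $f$. Put $z=\sum b_nA_n\in\cH$, so
that $(\Theta f)(1)=(zf)(1)$ for all $f$. Operators at different places commute,
hence
$$(\Theta f)(n)=(\Theta A'_nf)(1)=(zA'_nf)(1)=(zf)(n).\qedhere$$
\end{proof}

So $\Theta_{\lambda,a}$ acts on a one dimensional $\cH$-module by a scalar which
depends only on the action of the $T_s$ and $T_\tau$. We shall compute this
scalar far out in the cusp. Write $n\in\cW$ as $t^y\dot w$, with $y$ a
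cocharacter and $\dot w$ a $k$-point of the normalizer of $T$. We say that $n$ is
\emph{deep} if $\pair{y,\beta}\leq-C$ for every positive root $\beta$. Here
$C\geq2$ is a constant, large enough in terms of $\lambda$ and $a$.

\begin{lemma}\label{deep}
Let $P\in k[t]$ be the monic polynomial of $a$, let $d$ be its degree, and put
$e=t^d/P(0)$. If $n$ is deep, then
$$\Theta_{\lambda,a}f(n)=
\sum_\mu q_a^{\pair{\lambda+\mu,\rho}}m_\lambda(\mu)f(e^\mu n),$$
and $l(e^\mu n)=l(n)-2d\pair{\mu,\rho}$ for the weights $\mu$ of $V_\lambda$.
\end{lemma}

\begin{proof}
Put $K=J_0J_\infty K^S$. Suppose first that $n=t^y\dot w$ with
$\pair{y,\beta}\leq-1$ for all $\beta>0$. Then $nKn^{-1}$ contains $N_\beta(D)$
for all $\beta>0$, where $D=t^{-1}\cO_\infty\times\prod_{x\neq\infty}\cO_x$. We
have $\A=F+D$. By induction along a central series of $N$ with quotients the root
groups, we get $N(\A)=N(F)\cdot(N(\A)\cap nKn^{-1})$. Therefore
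\begin{equation}\label{invariance}
f(un)=f(n)\quad\text{for all }u\in N(\A).
\end{equation}

Take $\varpi=P/t^d\in F$ as uniformizer at $a$. It is a unit at the other points
of $\Gm$, it has value $1$ at $\infty$, and $\varpi^{-1}\in e(1+t\cO_0)$. Let
$x\in N(F_a)\varpi^\mu K_a$, placed at $a$. Multiplying $nx$ on the left by
$\varpi^{-\mu}\in T(F)$, we see that
$$nx\in T(F)\,N(\A)\,(e^\mu n)\,K.$$
Only finitely many $\mu$ occur on the support of $\sigma_{\lambda,a}$. For deep
$n$ we may thus apply (\ref{invariance}) to each $e^\mu n$, which gives
$f(nx)=f(e^\mu n)$. The formula now follows from (\ref{satake}).

Finally $l(t^y\dot w)=\sum_{\beta>0}|\pair{y,\beta}+\epsilon_\beta|$, where
$\epsilon_\beta\in\{0,\pm1\}$ depends only on $\dot w$. In the range considered
this is $-2\pair{y,\rho}$ plus a constant, and passing from $n$ to $e^\mu n$
replaces $y$ by $y+d\mu$.
\end{proof}

Define $\fSt(n)=(-q)^{l(n)}$. By Lemma \ref{Ts} we have $T_s\fSt=-\fSt$ and
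$T_\tau\fSt=\fSt$. Its reduction modulo $p$ is the characteristic function
$\delta$ of $T(k)\subset\cW$.

\begin{lemma}\label{one}
We have $\Theta_{\lambda,a}\delta=\delta$ for all $\lambda$ and $a$.
\end{lemma}

\begin{proof}
By Lemma \ref{inH}, $\fSt$ is an eigenvector of $\Theta_{\lambda,a}$. We evaluate
at a deep element. Since $G$ is simply connected, the $\pair{\mu,\rho}$ are
integers, and Lemma \ref{deep} shows that the eigenvalue is
$$\sum_\mu q_a^{\pair{\lambda+\mu,\rho}}m_\lambda(\mu)\,q_a^{-2\pair{\mu,\rho}}
=\sum_\mu q_a^{\pair{\lambda-\mu,\rho}}m_\lambda(\mu)\equiv1\mod p.\qedhere$$
\end{proof}

Let $\cF_r$ be the space of functions $\cW\to\overline\F_p$ supported in length
at most $r$, with $\cF_{-1}=0$. By Lemma \ref{Ts} it is stable under $\cH$. Since
$\#T(k)$ is prime to $p$, the quotient $\cF_r/\cF_{r-1}$ is a direct sum of lines
$L(w,\chi)$. Here $w\in\cW/T(k)$ has length $r$, $\chi$ is a character
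$T(k)\to\overline\F_p^\times$, and $L(w,\chi)$ consists of the functions on the
coset $w$ with $f(n\tau)=\chi(\tau)f(n)$.

Let $A(w)$ be the set of ascents of $w$, and
$\Delta_\chi=\{s\in\Delta:\chi\circ h_s=1\}$. By Lemma \ref{Ts} each line is
stable under $\cH$, with the action
\begin{equation}\label{character}
T_\tau\mapsto\chi(\tau),\qquad
T_s\mapsto\begin{cases}-1&\text{if }s\in A(w)\cap\Delta_\chi,\\
0&\text{otherwise}.\end{cases}
\end{equation}
The line $L(1,1)$ is spanned by $\delta$.

\begin{lemma}\label{lines}
If $\lambda\neq0$ and $(w,\chi)\neq(1,1)$, then $\Theta_{\lambda,a}$ acts by zero
on $L(w,\chi)$.
\end{lemma}

\begin{proof}
Suppose first that $w$ is the class of a deep element $n$. Modulo $p$, only the
term $\mu=w_0\lambda$ remains in Lemma \ref{deep}. The element
$e^{w_0\lambda}n$ has length $l(n)+2d\pair{\lambda,\rho}>l(n)$. So
$\Theta_{\lambda,a}f(n)=0$ for $f\in\cF_{l(n)}$, as required.

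In general, by Lemma \ref{inH} and (\ref{character}), it suffices to find a deep
$w'$ with $A(w')\cap\Delta_\chi=A(w)\cap\Delta_\chi$. We first choose a nonempty
proper subset $A\subset\Delta$ with $A\cap\Delta_\chi=A(w)\cap\Delta_\chi$. If
$w\neq1$, take $A=A(w)$. If $w=1$, then $\chi\neq1$. The groups $h_s(k^\times)$
generate $T(k)$, so some $s$ lies outside $\Delta_\chi$, and we take
$A=\Delta\setminus\{s\}$.

The roots $\beta_s$ are the simple roots and the opposite of the highest root. Up
to scaling they satisfy a single linear relation, and its coefficients are
positive. As $A$ is nonempty and proper, there is thus a regular cocharacter $y'$
with $\pair{y',\beta_s}>0$ exactly for $s\in A$. Choose $\dot w$ such that
$\dot wy'$ is antidominant, and let $y=m\dot wy'$ with $m$ large. Then
$t^y\dot w$ is deep, and it sends $\alpha_s$ to
$(\dot w\beta_s,\,m_s+m\pair{y',\beta_s})$. Its set of ascents is therefore $A$.
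\end{proof}

\begin{proposition}\label{modp}
Let $\bar f:\cW\to\overline\F_p$ be nonzero and finitely supported. Each of the
following conditions implies that $\bar f$ is a multiple of $\delta$:
\begin{itemize}
\item[i/] $\Theta_{\lambda,a}\bar f=c\bar f$ with $c\neq0$, for some $a$ and some
$\lambda\neq0$;
\item[ii/] $T_\tau\bar f=\bar f$ and $T_s\bar f=-\bar f$ for all $\tau$ and $s$.
\end{itemize}
\end{proposition}

\begin{proof}
Assume i/, and let $r$ be minimal with $\bar f\in\cF_r$. The image of $\bar f$ in
$\cF_r/\cF_{r-1}$ is an eigenvector with nonzero eigenvalue. By Lemma \ref{lines}
we have $r=0$ and $\bar f\in L(1,1)$.

Assume ii/. If $l(n)>0$, some $s$ is not an ascent of $n$, and Lemma \ref{Ts}
gives $-\bar f(n)=q\bar f(nn_s)=0$. So $\bar f$ is supported on $T(k)$, where it
is constant.
\end{proof}

We return to a split reductive group $G$ with irreducible root system. Let
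$\iota:\Gsc\to G$ be the simply connected cover of its derived group. The groups
$I_0,J_0$ and the operators $T_s,T_\tau$ are now those of $\Gsc$, acting through
$\iota$. We say that $f$ is \emph{Steinberg at $0$} if it is fixed by $I_0$ and
$T_sf=-f$ for all $s$. Every twist of the Steinberg representation of $G(F_0)$
contains a nonzero vector of this kind \cite{bo}. Let $Q^+$ be the set of nonzero
dominant elements of the coroot lattice.

\begin{lemma}\label{sc}
Let $f$ be an eigenform on $G$. There is $\eta\in T(\cO_0)\times T(F_\infty)$
such that $f'(g)=f(\iota(g)\eta)$ is an eigenform on $\Gsc$, with the same
eigenvalues $c_{\lambda,a}$ for $\lambda\in Q^+$. If $f$ transforms under a
character of $I_0/J_0$, so does $f'$, with the same character. If $f$ is fixed by
$I_0$ and $T_sf=cf$, then $T_sf'=cf'$.
\end{lemma}

\begin{proof}
We have $G(\A)=\iota(\Gsc(\A))T(\A)$. Since $k[t]$ is principal, we also have
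$T(\A)=T(F)T(F_\infty)\prod_{x\neq\infty}T(\cO_x)$. The group $T(F)$ normalizes
$\iota(\Gsc(\A))$, so $f'\neq0$ for some $\eta$.

The support of $f'$ has finite image in the set of bundles on $\mathbf P^1$ under
the adjoint group. For $\Gsc$ and for the adjoint group, bundles are classified
by dominant cocharacters, and the map between these two sets is injective. Hence
$f'$ has compact support modulo $\Gsc(F)$.

The map $\iota$ embeds $\Gsc(F_a)/\Gsc(\cO_a)$ in $G(F_a)/K_a$, compatibly with
the action of $N(F_a)$. For $\lambda\in Q^+$ its image contains the support of
$\sigma_{\lambda,a}$. By (\ref{satake}), $\sigma_{\lambda,a}\circ\iota$ is the
corresponding function for $\Gsc$, which gives the assertion on eigenvalues.
Finally, conjugation by $T(\cO_0)$ preserves $I_0$, $J_0$ and $I_0n_sI_0$, and is
trivial on $I_0/J_0$.
\end{proof}

Putting these results together, we answer the third question.

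\begin{theorem}\label{auto}
Let $G$ be a split reductive group with irreducible root system. Let $f$ be an
eigenform over $k(t)$ which is unramified on $\Gm$, with arbitrary level at $0$
and $\infty$.
\begin{itemize}
\item[i/] One of the following holds, simultaneously for all closed points $a$ of
$\Gm$ and all $\lambda\in Q^+$:
\begin{itemize}
\item[(a)] $c_{\lambda,a}\equiv1\bmod\mathfrak m$ and
$\pair{\lambda,\nu_a}=\pair{\lambda,\rho}$;
\item[(b)] $c_{\lambda,a}\equiv0\bmod\mathfrak m$ and
$\pair{\lambda,\nu_a}<\pair{\lambda,\rho}$.
\end{itemize}
\item[ii/] If $f$ is Steinberg at $0$, then {\rm(a)} holds. For semisimple $G$
this says that $\nu_a=\rho$ at every point.
\item[iii/] Conversely, if $f$ is fixed by $J_0$ and {\rm(a)} holds, then $f$ is
Steinberg at $0$.
\end{itemize}
\end{theorem}

\begin{proof}
Given an eigenform, we pass to $\Gsc$ by Lemma \ref{sc}. The resulting form has
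compact support, so it takes finitely many values. We then apply Lemma
\ref{reduce}, with $J=J_\infty$ if the form is already fixed by $J_0$, and with
$J=J_0J_\infty$ otherwise. This gives a nonzero finitely supported function on
$\cW$, which we call a reduction of the eigenform. When $J=J_\infty$, the
reduction satisfies modulo $\mathfrak m$ the relations at $0$ listed in Lemma
\ref{sc}.

Let $\bar f$ be a reduction of $f$. If some $c_{\lambda,a}$ with $\lambda\in Q^+$
is a unit, or if $f$ is Steinberg at $0$, then $\bar f$ is a multiple of $\delta$
by Proposition \ref{modp}. All the $c_{\lambda,a}$, $\lambda\in Q^+$, are then
congruent to $1$ by Lemma \ref{one}. The assertions on $\nu_a$ follow from Lemma
\ref{vertex} for $\Gsc$, as $Q^+$ is stable under $\lambda\mapsto\lambda^*$. This
proves i/ and ii/.

For iii/, note that every reduction of an eigenform satisfying (a) is a multiple
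of $\delta$. Decompose $f$ under the group $I_0/J_0$, whose order is prime to
$p$. A nonzero component with nontrivial character would have a reduction which
is not fixed by this group, whereas $\delta$ is fixed. So $f$ is fixed by $I_0$.
Then $f_s=(1+T_s)f$ is fixed by the parahoric subgroup $I_0\cup I_0n_sI_0$, and
$T_sf_s=qf_s$. If $f_s\neq0$, it is an eigenform satisfying (a) with a reduction
killed by $T_s$. This contradicts $T_s\delta=-\delta$, so $f_s=0$ for all $s$.
\end{proof}

\begin{remark}
The eigenforms that define the Kloosterman sheaves of \cite{hny}, with trivial
multiplicative character, are cuspidal and Steinberg at $0$. Part ii/ therefore
contains the statement expected in \cite[Remark 1.2.5]{xz}, as the case where the
component at $\infty$ is a simple supercuspidal representation.
\end{remark}

\section{Applications}

\subsection{Local systems on $\Gm$ and on the affine line}

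We now answer the second question.

\begin{theorem}\label{galois}
Let $\cL$ be a local system of rank $n$ on $\Gm$ over $k$.
\begin{itemize}
\item[i/] If $\cL$ is ordinary at one closed point, it is ordinary at all of
them.
\item[ii/] If the nilpotent monodromy operator of $\cL$ at $0$ has a single
Jordan block, then $\cL$ is ordinary at every closed point.
\item[iii/] If $\cL$ is irreducible, $n\geq2$, and $\cL$ is unramified at $0$,
then it is ordinary at no closed point.
\end{itemize}
\end{theorem}

\begin{proof}
For $G=\GL_n$ with $n\geq2$, case (a) of Theorem \ref{auto} says that
consecutive slopes differ by $1$ at every point. In case (b) this happens at no
point. So for irreducible $\cL$ of rank at least $2$, the three assertions follow
from (A), (B) and the corresponding parts of that theorem. For iii/ we use a
vector fixed by $\GL_n(\cO_0)$, which satisfies $T_sf=qf$. Rank one is trivial,
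and Lemma \ref{constituents} gives i/ in general.

It remains to prove ii/ for reducible $\cL$. Define the slopes at $0$ by means of
a lift of Frobenius in the decomposition group. This lift conjugates the
monodromy operator to its multiple by $q^{\pm1}$. As there is a single Jordan
block, the slopes of $\cL$ at $0$ have the form $c,\dots,c+n-1$. Each irreducible
constituent also has a single Jordan block. So its slopes are spaced by $1$ at
$0$, and, by the irreducible case, at every point $a$ of $\Gm$. By (A) they have
the same mean at $0$ and at $a$, hence they coincide. Thus $\cL$ has the same
slopes at $a$ as at $0$.
\end{proof}

Part i/ does not extend to the line with three points removed, as the Legendre
family shows.

\subsection{Abelian schemes and Drinfeld modular Jacobians}

In this subsection ``ordinary'' has its usual meaning for abelian varieties.
Consider abelian schemes over $U$ such that the irreducible constituents of their
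first $\overline\Q_\ell$-cohomology sheaf have rank at most two. We call them
\emph{of type $\GL_2$}. Examples are the abelian schemes of dimension $g$ with
multiplication by a number field of degree $g$.

\begin{corollary}\label{abelian}
If an abelian scheme of type $\GL_2$ over $U$, of any dimension, has one ordinary
closed fibre, then all its closed fibres outside $\Sigma(U,2)$ are ordinary. When
$U=\Gm$, all its closed fibres are ordinary.
\end{corollary}

\begin{proof}
At the given point every slope is $0$ or $1$. A constituent which has both slopes
there is an ordinary local system of rank two. It keeps these slopes outside
$\Sigma(U,2)$ by Theorem \ref{uniform} and (A), and everywhere on $\Gm$ by
Theorem \ref{galois}. Any other constituent has mean slope $0$ or $1$. Its slopes
are then constant, because they lie in $[0,1]$ at every point.
\end{proof}

For nonconstant $\mathfrak n\in k[t]$, let $J_0(\mathfrak n)$ be the Jacobian
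over $k(t)$ of the Drinfeld modular curve $X_0(\mathfrak n)$.

\begin{corollary}
For all but finitely many primes $\mathfrak p$ of $k[t]$, the Jacobians
$J_0(\mathfrak n^r)$ have ordinary reduction at $\mathfrak p$ for every
$r\geq1$. The Jacobians $J_0(t^r)$ have ordinary reduction at every prime
$\mathfrak p\neq(t)$.
\end{corollary}

\begin{proof}
By \cite{dr,gre}, $J_0(\mathfrak n^r)$ extends to an abelian scheme of type
$\GL_2$ over $U=\mathrm{Spec}\,k[t,\mathfrak n^{-1}]$, and it has purely toric
reduction at $\infty$. So its generic fibre is ordinary, and hence so is some
closed fibre. The curve $U$ does not depend on $r$, and Corollary \ref{abelian}
applies.
\end{proof}

\subsection{An example with a smaller gap}

Theorem \ref{uniform} has no analogue for arbitrary generic polygons. Let
$p\geq11$ be congruent to $2$ modulo $3$, let $\psi$ be a nontrivial additive
character of $k$, and let $P\in k[t]$ be nonconstant. The sums
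$$-\sum_{x\in k_a}\psi\bigl(\Tr_{k_a/k}(x^3+P(a)x)\bigr)$$
are the Frobenius traces of a local system of rank two on the affine line. By the
determination of the first vertex in \cite[Theorem 1.1]{sz} and
\cite[\S5.4]{bl}, its smaller slope at $a$ equals $\frac{p+1}{3(p-1)}$ exactly
when the coefficient of $x^{p-1}$ in $(x^3+P(a)x)^{(p+1)/3}$ is nonzero. This
coefficient is $P(a)/3$. So the Newton polygon jumps exactly at the zeros of $P$,
which can be prescribed at will. These local systems are irreducible, since a
local system of rank one has constant slope.

\begin{thebibliography}{99}

\bibitem{as} A. Ash, G. Stevens, \emph{Modular forms in characteristic $\ell$ and
special values of their $L$-functions}, Duke Math. J. 53 (1986).

\bibitem{bl} R. Blache, \emph{First vertices for generic Newton polygons}, arXiv
preprint, 2009.

\bibitem{bo} A. Borel, \emph{Admissible representations of a semi-simple group
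over a local field with vectors fixed under an Iwahori subgroup}, Invent. Math.
35 (1976).

\bibitem{de} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52
(1980).

\bibitem{dr} V. Drinfeld, \emph{Elliptic modules}, Mat. Sb. 94 (1974).

\bibitem{dk} V. Drinfeld, K. Kedlaya, \emph{Slopes of indecomposable
$F$-isocrystals}, Pure Appl. Math. Q. 13 (2017); arXiv:1604.00660.

\bibitem{dw} B. Dwork, \emph{Bessel functions as $p$-adic functions of the
argument}, Duke Math. J. 41 (1974).

\bibitem{gre} E.-U. Gekeler, M. Reversat, \emph{Jacobians of Drinfeld modular
curves}, J. reine angew. Math. 476 (1996).

\bibitem{gr} B. Gross, \emph{On the Satake isomorphism}, in: Galois
representations in arithmetic algebraic geometry, LMS Lecture Note Ser. 254,
1998.

\bibitem{har} G. Harder, \emph{Chevalley groups over function fields and
automorphic forms}, Ann. of Math. 100 (1974).

\bibitem{hat} S. Hattori, \emph{Triviality of the Hecke action on ordinary
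Drinfeld cuspforms of level $\Gamma_1(t^n)$}, J. reine angew. Math. 792 (2022).

\bibitem{hny} J. Heinloth, B.-C. Ng\^o, Z. Yun, \emph{Kloosterman sheaves for
reductive groups}, Ann. of Math. 177 (2013); arXiv:1005.2765.

\bibitem{ll} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de
Langlands}, Invent. Math. 147 (2002).

\bibitem{vl} V. Lafforgue, \emph{Estim\'ees pour les valuations $p$-adiques des
valeurs propres des op\'erateurs de Hecke}, Bull. Soc. Math. France 139 (2011).

\bibitem{ol} R. Ollivier, \emph{Compatibility between Satake and Bernstein
isomorphisms in characteristic $p$}, Algebra Number Theory 8 (2014).

\bibitem{pr} A. Prasad, \emph{Almost unramified automorphic representations for
split groups over $\F_q(t)$}, J. Algebra 262 (2003).

\bibitem{qx} Y. Qin, D. Xu, \emph{Irregular Hodge filtration of hypergeometric
differential equations}, arXiv:2308.05138.

\bibitem{sz} J. Scholten, H. J. Zhu, \emph{Slope estimates of Artin--Schreier
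curves}, Compositio Math. 137 (2003).

\bibitem{sp} S. Sperber, \emph{Congruence properties of the hyperkloosterman
sum}, Compositio Math. 40 (1980).

\bibitem{vi} M.-F. Vign\'eras, \emph{Pro-$p$-Iwahori Hecke ring and supersingular
$\overline\F_p$-representations}, Math. Ann. 331 (2005).

\bibitem{xz} D. Xu, X. Zhu, \emph{Bessel $F$-isocrystals for reductive groups},
Invent. Math. 227 (2022); numbering as in arXiv:1910.13391.

\end{thebibliography}

\end{document}
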